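\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,bm}
\title[Equations with few coefficients over function fields]{Diophantine equations with few coefficients over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\KK{\mathbf{K}}
\def\kk{\mathbf{k}}
\def\ZZ{\mathbf{Z}}
\def\st{\operatorname{st}}
\def\ev{\operatorname{ev}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\begin{abstract}
Let $f(x,y)$ be an absolutely irreducible polynomial over $\Q(t)$ with $s+1$ nonzero coefficients, defining a non-constant curve. We show that, if the genus is large enough in terms of $s$, then the number of solutions of $f(x,y)=0$ in $\Q(t)$ is bounded in terms of $s$ alone. This proves the function field analogue of a conjecture of Siegel, apart from finitely many genera for each $s$. For Thue equations $F(x,y)=m$ of large degree we obtain the bound $40s+24$, whatever $m$ is. We also prove an $abc$ inequality for the values of sparse polynomials that is uniform in the coefficients.
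\end{abstract}
\maketitle

\section{Introduction}

Let $f(x,y)$ be a polynomial with integer coefficients that defines an irreducible curve of positive genus. Siegel \cite{Sie} proved that
\begin{equation}\label{eq}
f(x,y)=0
\end{equation}
has finitely many integer solutions, and suggested that their number has a bound depending only on the number of coefficients of $f$. Chowla \cite{Ch} found counterexamples of genus one. We know of none of higher genus.

Most work on the conjecture concerns Thue equations
\begin{equation}\label{thue}
F(x,y)=\sum_{j=0}^s a_jx^{n_j}y^{n-n_j}=m,\qquad 0=n_0<\dots<n_s=n,
\end{equation}
and allows the bound to depend on $m$. Following Schmidt \cite{S87}, Mueller and Schmidt \cite{MS} bounded the number of solutions of $|F(x,y)|\le m$ by $\ll s^2m^{2/n}(1+\log m^{1/n})$, and conjectured that the dependence on $s$ is linear. Linear bounds under conditions on the discriminant were obtained by Akhtari and Bengoechea \cite{AB} and by Bengoechea \cite{Ben}.

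Over function fields one can hope to prove what Siegel asked for, a bound that involves neither the degree nor the size of any coefficient. Mueller \cite{Mu} did this for binomial Thue equations of large degree, counting solutions up to constant factors. Her method was extended to diagonal equations in \cite{BoMu}, and equations in one variable were treated in \cite{BMZ}. The uniform bounds of Caporaso \cite{Cap} apply to general curves, but they depend on the genus and on the number of places of bad reduction.

Here we treat equations \eqref{eq} of arbitrary shape, and we count all rational solutions. Let $K$ be a function field in one variable, of genus $\gamma$, with field of constants $k$ of characteristic zero. A curve over $K$ is \emph{non-constant} if it is not birational over $\bar kK$ to a curve defined over $\bar k$. The genus of a curve is always its geometric genus.

\begin{thm}\label{th1}
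Let $K$ be a function field over a number field, or let $K=\R(t)$. For each $s$ there is a number $c=c(s,K)$ with the following property. Let $f\in K[x,y]$ be absolutely irreducible, with at most $s+1$ nonzero coefficients. If the curve $f=0$ is non-constant and has genus greater than $c$, then \eqref{eq} has at most $c$ solutions in $K^2$.
\end{thm}

Some condition on $k$ is needed, since $x^n-1+t(y^n-1)=0$ has at least $n^2$ solutions in $\mathbb C(t)$. For every $k$, however, the solutions satisfy a second equation with few coefficients.

\begin{thm}\label{th2}
There is a number $c=c(s,\gamma)$ with the following property. Let $f\in K[x,y]$ be absolutely irreducible, with at most $s+1$ nonzero coefficients. If the curve $f=0$ is non-constant and has genus greater than $c$, then there is $g\in K[x,y]$, prime to $f$ and with at most $c$ nonzero coefficients, that vanishes at all solutions of \eqref{eq} in $K^2$.
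\end{thm}

Theorem \ref{th1} follows quickly. The curve with function field $K$ has a point, hence infinitely many points, over some field $L\supset k$ which is $\R$ or a finite extension of $\Q_2$. When we specialize at a general one, $f$ and $g$ stay coprime and their common zeros in $K^2$ stay distinct. By theorems of Khovanskii \cite{Kh} and Rojas \cite[Theorem 1 and Remark 1]{Ro}, the number of isolated zeros in $L^2$ of a polynomial system is bounded in terms of $L$ and the number of monomials.

For Thue equations we obtain the linear dependence on $s$ predicted by Mueller and Schmidt, and no dependence on $m$.

\begin{thm}\label{th3}
Suppose that $K$ can be ordered, as $\Q(t)$ and $\R(t)$ can. Let $a_0,\dots,a_s,m\in K^*$, and assume that $F(x_0x,y_0y)/m\notin k[x,y]$ for all $x_0,y_0\in K^*$. If $n>c(s,\gamma)$, then \eqref{thue} has at most
$$40s+24$$
solutions in $K^2$.
\end{thm}

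The order of magnitude is sharp, since $y^{sd}+t\prod_{i=1}^s(x^d-i^dy^d)=1$ has the solutions $(i,1)$.

The main step towards Theorem \ref{th2} is an inequality of $abc$ type. Let $v$ run over the places of $\bar kK$. For $\Delta=\sum_a\delta_ax^a$ and $x\in K^*$ with $\Delta(x)\neq0$, put
\begin{equation}\label{lambda}
\lambda_v(x)=v(\Delta(x))-\min_av(\delta_ax^a)\ge0,\qquad \eta(x)=\sum_v\lambda_v(x).
\end{equation}
So $\eta(x)$ counts the zeros of $\Delta(x)$ that remain once the common factor of its terms is removed. We show that almost all of them are simple.

\begin{thm}\label{th4}
For $\eps>0$ there is a number $c=c(s,\gamma,\eps)$ with the following property. Let $\Delta\in K[x]$ be squarefree, of degree greater than $c$, with $\Delta(0)\neq0$ and at most $s+1$ nonzero coefficients. Then
$$|\{v:\lambda_v(x)=1\}|\ge(1-\eps)\eta(x)$$
for all $x\in K$, except the roots of a nonzero polynomial with at most $c$ terms.
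\end{thm}

Over $\Q(t)$ there are at most $2c$ exceptions, by Descartes' rule.

The numbers $c$ come from a compactness argument and are not explicit. We do not treat curves of genus between $2$ and $c$. For those the question belongs to the function field analogue of the uniformity conjecture of Caporaso, Harris and Mazur \cite{CHM}. Our proofs use differentiation and do not apply to number fields.

\section{Preliminaries}\label{pre}

We may assume that $k$ is algebraically closed in Theorems \ref{th2} and \ref{th4}. Indeed, if a polynomial over $\bar kK$ vanishes at a $K$-rational point, so do its components with respect to a $K$-basis of $\bar kK$.

\subsection{Heights}
For a nonzero tuple $\bm z$ put $v(\bm z)=\min_iv(z_i)$ and $h(\bm z)=-\sum_vv(\bm z)$. For $z\in K$ put $h(z)=h(1,z)$. The valuation and height of a polynomial are those of its tuple of coefficients. By Gauss's lemma, $h(fg)=h(f)+h(g)$. We write $S(z)$ for the set of zeros and poles of $z\neq0$, so that $|S(z)|\le2h(z)$. Fix $t\in K$ with $1\le h(t)\le\gamma+1$, and write $z'=dz/dt$. Then $\sum_v|v(dt)|=O_\gamma(1)$, and
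\begin{equation}\label{logder}
h(z'/z)\le|S(z)|+O_\gamma(1).
\end{equation}

\subsection{Ultraproducts}
We will argue by contradiction, starting from a sequence of counterexamples over fields $K_\nu/k_\nu$ of genus $\gamma$. Fix a non-principal ultrafilter, and let $\KK,\kk,\ZZ$ be the ultraproducts of the $K_\nu$, the $k_\nu$ and copies of $\Z$. We refer to \cite{Go} for the basic facts.

An \emph{internal} set is an ultraproduct of sets. A place of $\KK$ means an element of the ultraproduct of the sets of places, and all our sets of places are internal. Valuations, heights, sums over places, derivatives and powers $x^a$ with $a\in\ZZ$ are defined factor by factor, and the usual rules hold by \L o\'s's theorem. A nonempty internal subset of $\ZZ_{\ge0}$ has a least element. We also use \emph{saturation}: countably many internal conditions on countably many unknowns have a solution as soon as every finite subfamily has one.

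The letters $c,C,\eps,N$ denote ordinary numbers. For $H\in\ZZ$, $H\ge1$, we write $a=O(H)$ if $|a|\le CH$ for some $C$, and $a=o(H)$ if $|a|\le\eps H$ for all $\eps>0$. If $a=O(H)$, then $\st(a/H)$ is the real number infinitely close to $a/H$. We call $H$ \emph{finite} if $H\in\Z$, and \emph{infinite} otherwise. Put
$$\kk_H=\{z\in\KK:h(z)=o(H)\},\qquad \KK_H=\{z\in\KK:h(z)=O(H)\}.$$
These fields are algebraically closed in $\KK$ by Gauss's lemma, and closed under differentiation by \eqref{logder}. If $H$ is finite, then $\kk_H=\kk$.

Consider the internal divisors $(d_v)$ with hyperreal coefficients and $\sum|d_v|=O(H)$, modulo those with $\sum|d_v|=o(H)$. They form a real vector space with norm $\st(\sum|d_v|/2H)$. We denote by $[z]$ the class of the divisor of $z\in\KK_H^*$. Its norm is $\st(h(z)/H)$, so $[z]=0$ if and only if $z\in\kk_H$. If $x^n\in\KK_H^*$ and $a=O(n)$, then
\begin{equation}\label{class}
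[x^a]=\st(a/n)\,[x^n].
\end{equation}

\subsection{Almost units}
An \emph{almost unit} (at scale $H$) is an element $u\in\KK_H^*$ with $|S(u)|=o(H)$. Then $u'/u\in\kk_H$, by \eqref{logder} if $H$ is infinite, and because $u\in\kk$ if $H$ is finite. The next lemma is a standard fact of differential algebra.

\begin{lemma}\label{indep}
Almost units that are distinct modulo $\kk_H^*$ are linearly independent over $\kk_H$.
\end{lemma}
\begin{proof}
A shortest relation can be written $1+u_2+\dots+u_r=0$. Its derivative $\sum(u_j'/u_j)u_j=0$ is shorter, so all $u_j'$ vanish. Then $u_2\in\kk$, a contradiction.
\end{proof}

Let $\Gamma$ be a finitely generated group of almost units. The group $[\Gamma]\cong\Gamma/(\Gamma\cap\kk_H^*)$ is free, and by the lemma $\kk_H(\Gamma)$ is a field of rational functions. Hence any injective homomorphism $\ell:[\Gamma]\to\R$ defines a valuation $\mu_\ell$ of $\kk_H(\Gamma)$, trivial on $\kk_H$, with $\mu_\ell(u)=\ell([u])$ for $u\in\Gamma$. Each nonzero $z\in\kk_H(\Gamma)$ has a unique \emph{leading term} $\hat z\in\kk_H^*\Gamma$ with $\mu_\ell(z-\hat z)>\mu_\ell(z)$.

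\subsection{Sparse polynomials}
A \emph{sparse polynomial} is a sum $f=\sum_{a\in A}c_a\bm x^a$, where the \emph{support} $A\subset\ZZ^d$ is an ordinary finite set and $c_a\in\KK^*$. It represents a sequence of Laurent polynomials with a bounded number of terms. For $\bm x\in(\KK^*)^d$ put $\eta(\bm x)=h((c_a\bm x^a)_{a\in A})$, in agreement with \eqref{lambda}. Clearly
\begin{equation}\label{ratio}
h\big((\bm x/\bm y)^{a-b}\big)\le\eta(\bm x)+\eta(\bm y)\qquad(a,b\in A).
\end{equation}
To \emph{rescale at} $\bm x_0$ means to replace $f(\bm x)$ by $f(\bm x_0\bm x)$, divided by one of its coefficients, and each point $\bm x$ by $\bm x/\bm x_0$. This preserves $\eta$ and $\lambda_v$, and the new coefficients have height at most $\eta(\bm x_0)$.

Let $d=1$. The \emph{degree} of $f$ is $\max A-\min A$. If $\Lambda\subset\ZZ$ is a finitely generated group, the sparse polynomials with support in $\Lambda$ form a ring $\KK[\Lambda]$. This is an ordinary ring of Laurent polynomials in $\operatorname{rank}\Lambda$ variables. It has the $\KK$-derivation $\theta$ with $\theta x^a=ax^a$. We note that
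\begin{equation}\label{theta}
\Delta_1\nmid\theta\Delta_1\qquad\text{for every irreducible }\Delta_1\in\KK[\Lambda].
\end{equation}
Otherwise the quotient would lie in $\KK$, by comparison of supports, and $\Delta_1$ would be a monomial.

\section{General strategy for Theorems \ref{th2} and \ref{th4}}\label{strategy}

\textbf{Definition of the width.} The width of $A\subset\ZZ^2$ is the least value of $\max_{a,b\in A}e\cdot(a-b)$ for $e\in\ZZ^2\setminus\{0\}$.

\begin{prop}\label{pwide}
Let $f$ be a sparse polynomial in two variables whose support $A$ has infinite width, and suppose that $\eta$ never vanishes. Then there are finitely many polynomials with support in $A$, none a scalar multiple of $f$, whose product vanishes at all zeros of $f$ in $(\KK^*)^2$.
\end{prop}

Curves of finite width, such as $y^2=\Delta(x)$, are harder. We view them as covers of the $x$-line and study the values of the branch polynomial.
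\smallskip

\textbf{Definition of dense sets.} An internal set $X\subset\KK^*$ is dense if no nonzero sparse polynomial vanishes on all of $X$. A finite union of internal sets that are not dense is not dense.
\smallskip

\textbf{Definitions of $\Sigma(x)$ and $\beta(x)$.} Given $\Delta\in\KK[\Lambda]$ and a set of places $S_0$, put
$$\Sigma(x)=\{v:\lambda_v(x)\ge2\}\cup\{v\in S_0:\lambda_v(x)=1\},\qquad\beta(x)=\sum_{v\in\Sigma(x)}\lambda_v(x).$$

\begin{prop}\label{psimple}
Let $\Delta\in\KK[\Lambda]$ be squarefree, of infinite degree. Let $X$ be a dense set containing no zero of $\Delta$, with $H_0=\min_X\eta\ge1$, and let $|S_0|=O(H_0)$. Then $\beta(x)=o(\eta(x))$ for some $x\in X$.
\end{prop}

Let $E$ be a finite extension of the fraction field $\KK(\Lambda)$, with $\KK$ algebraically closed in $E$. Let $\Delta$ be the product of the irreducible elements of $\KK[\Lambda]$ that ramify in $E$. By purity of the branch locus \cite[X.3.1]{SGA}, the normalization $Y$ of $\operatorname{Spec}\KK[\Lambda][1/\Delta]$ in $E$ is a finite \'etale cover. We say that $x\in\KK^*$ \emph{lifts} if $\Delta(x)\neq0$ and $Y$ has a $\KK$-rational point above $x$. In the next statement $\eta$ and $\beta$ refer to $\Delta$.

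\begin{prop}\label{pcover}
Suppose that $x_0$ lifts.
\begin{enumerate}
\item[(a)] If $\eta(x_0)=0$, then, after rescaling at $x_0$, the extension $E$ has a generator whose minimal polynomial has coefficients in $\kk[\Lambda]$.
\item[(b)] If $\eta(x_0)\ge1$, there is a set $S_0$ of $O(\eta(x_0))$ places such that no $x$ that lifts has $\eta(x)\ge1$ and $\beta(x)+|S(x/x_0)|=o(\eta(x))$.
\end{enumerate}
\end{prop}

We first deduce the theorems from these propositions.

\begin{proof}[Proof of Theorem \ref{th4}]
Take a counterexample $\Delta_\nu$ for each $c=\nu$. These define a sparse polynomial $\Delta\in\KK[\Lambda]$ of infinite degree. It is squarefree, because a repeated factor would give one of $\Delta_\nu$ for almost all $\nu$. The $x$ with $x\Delta(x)\neq0$ that violate the inequality form a dense set, on which $\beta(x)>\eps\eta(x)$ with $S_0=\emptyset$. This contradicts Proposition \ref{psimple}.
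\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take a counterexample $f_\nu$ for each $c=\nu$, and let $f$ be the resulting sparse polynomial. It suffices to find a sparse polynomial $g$ that vanishes at the zeros of $f$ in $(\KK^*)^2$, with $g_\nu$ prime to $f_\nu$ for almost all $\nu$. Multiplying $g$ by a monomial then gives a contradiction.

Suppose that the width is infinite. As the curves are non-constant, Proposition \ref{pwide} applies. Comparing Newton polygons, we see that $f_\nu$ divides none of the polynomials that it provides. We take their product for $g$.

Suppose that the width $d$ is finite. It is positive, since the genus is. After a monomial change of variables, $f\in\KK[\Lambda][y]$ has degree $d$ in $y$. It is irreducible over $\bar\KK(\Lambda)$, since a factorization would give one of almost all $f_\nu$. Let $E=\KK(\Lambda)[y]/(f)$, let $\Delta$ be as above, and let $n$ be the degree of $\Delta$. For almost all $\nu$, the curve $f_\nu=0$ is a cover of degree $d$ of the $x$-line which is unramified outside $0,\infty$ and the roots of $\Delta_\nu$. The genus tends to infinity, so $n$ is infinite by Hurwitz's formula.

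Let $X$ be the set of first coordinates of the zeros of $f$ in $(\KK^*)^2$. Remove from it the roots of $\Delta$ and those of the leading coefficient and the discriminant of $f$ with respect to $y$. If $X$ is not dense, we obtain a polynomial $g$ in $x$ alone. Suppose then that $X$ is dense. All its elements lift. Let $x_0\in X$ have the least $\eta$. We have $\eta(x_0)\ge1$ by Proposition \ref{pcover}(a), because the curves are non-constant. Take $S_0$ from Proposition \ref{pcover}(b), and then $x$ from Proposition \ref{psimple}. By \eqref{ratio},
$$|S(x/x_0)|\le2h(x/x_0)\le4\eta(x)/n=o(\eta(x)).$$
This contradicts Proposition \ref{pcover}(b).
\end{proof}

The proof of Proposition \ref{pwide} eliminates the coefficients by means of several solutions, as in \cite{Mu,BoMu}. Treating the monomials of a sparse polynomial as independent variables is a familiar device, see \cite{FMZ}. Bounding multiple zeros through the common zeros of a function and its derivative, and applying this to ramified covers of tori, is the method of Corvaja and Zannier \cite{CZ}. It was extended to any dimension in \cite{GSW,GNSW}, using ideas of Levin \cite{Le}. Those estimates require the height of the point to be much larger than that of the polynomial, see \cite[Theorem 4]{GNSW}. For a uniform count we must also handle points whose height is comparable with that of the coefficients, or smaller. The new step is to treat $N$ such points together, and to show that the coefficients then cost only $\sqrt N$ times their height.

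We prove Proposition \ref{pwide} in section \ref{swide}. Section \ref{swronsk} contains the estimates for several points, which we apply to Proposition \ref{psimple} in section \ref{ssimple}. Proposition \ref{pcover} is proved in section \ref{scover}. The proof of Theorem \ref{th3}, in section \ref{sthue}, is independent of these propositions.

\section{Infinite width, proof of Proposition \ref{pwide}}\label{swide}

We may assume that $0\in A$, and after each rescaling that $c_0=1$. Let $w$ be the width. If a coordinate of $\bm x/\bm y$ is not a unit at $v$, then some $(\bm x/\bm y)^{a-b}$ has a pole of order at least $w$ there. By \eqref{ratio}, the number of such places is at most
\begin{equation}\label{few}
|A|^2(\eta(\bm x)+\eta(\bm y))/w.
\end{equation}

It suffices to consider the set $X$ of zeros at which no proper subsum of $f$ vanishes, and we may assume that it is not empty. Let $H=\min_X\eta$, and rescale at a point where the minimum is attained. Suppose that $H=o(\eta(\bm x))$ for some $\bm x\in X$. By \eqref{few}, the terms $c_a\bm x^a$ are almost units at scale $\eta(\bm x)$. As no subsum vanishes, Lemma \ref{indep} puts them all in $\kk_{\eta(\bm x)}$, contrary to the definition of $\eta(\bm x)$. Hence $\eta(\bm x)=O(H)$ for each $\bm x\in X$.

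If the proposition fails, we can choose $\bm x_1,\bm x_2,\ldots\in X$ inductively so that any $|A|-1$ of the vectors $(\bm x_i^a)_{a\in A}$ are linearly independent. By Ramsey's theorem we may assume that the equivalence relation
$$a\sim b\iff(\bm x_i/\bm x_{i'})^{a-b}\in\kk_H$$
on $A$ is the same for all $i\neq i'$. Rescale at $\bm x_1$. By \eqref{ratio} and \eqref{few}, all $\bm x_i^a$ are almost units at scale $H$.

If there is only one class, all $\bm x_i^a$ lie in $\kk_H$. By Cramer's rule so do the $c_a$. Then $\eta(\bm x_1)=o(H)$, which is false.

Otherwise write $f=\sum f_j$ according to the classes, and choose $a_j$ in the $j$th class. Then $f_j(\bm x_i)\bm x_i^{-a_j}$ is a nonzero element of $V=\sum\kk_Hc_a$. Let $\Gamma$ be generated by the $\bm x_i^a$ with $i\le|A|^4+1$, and let $\mu$ be an extension to $\KK$ of a valuation $\mu_\ell$. It takes at most $|A|$ values on $V\setminus\{0\}$. Since $f(\bm x_i)=0$, there are $j\neq l$ with $\mu(f_j(\bm x_i))=\mu(f_l(\bm x_i))$. Two indices $i\neq i'$ share the pair $(j,l)$ and the values of $\mu$ on the two corresponding elements of $V$. Then $\mu((\bm x_i/\bm x_{i'})^{a_j-a_l})=0$, so $a_j\sim a_l$, a contradiction. \qed

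\section{Estimates for several points}\label{swronsk}

In this section $H$ is infinite. The first lemma is the usual Wronskian inequality \cite{BrMa}, combined with Steinmetz's device for small coefficients \cite{St}. We include the proof.

\begin{lemma}\label{W}
Let $V\subset\KK_H$ be a $\kk_H$-vector space of finite dimension $M\ge1$. Let $\mathcal B$ be a finite set of bases of $V$, let $\bm e\in\mathcal B$, and let $|S|=o(H)$. Then
\begin{equation}\label{Wineq}
\sum_{v\in S}\max_{\bm b\in\mathcal B}\sum_{j=1}^Mv(b_j)+M\sum_{v\notin S}v(\bm e)\le o(H).
\end{equation}
\end{lemma}
\begin{proof}
Let $\bm\tau$ consist of $1$ and the coordinates of all the $b_j$ with respect to $\bm e$. Let $L_l$ be the $\kk$-span of the products of $l$ entries of $\bm\tau$. Its dimension $d_l$ grows polynomially, so for any $\eps>0$ there is $l$ with $d_{l+1}\le(1+\eps)d_l$. The $\kk$-space $\bigoplus_jL_{l+1}e_j$ has dimension $Q=Md_{l+1}$. The Wronskian $W$ of a basis $\bm z$ of this space is nonzero, and independent of $\bm z$ up to $\kk^*$. Passing to a local parameter, we get
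$$v(W)\ge\sum_iv(z_i)-\tbinom Q2(1+v(dt)),\qquad v(W)\ge Qv(\bm z)-\tbinom Q2v(dt).$$
We use the second bound for $v\notin S$. For $v\in S$ we use the first, with a basis of $\bigoplus_jL_lb_j$ made of monomials in $\bm\tau$ times the $b_j$, completed by monomials times the $e_j$. If $\Xi$ is the left side of \eqref{Wineq}, summing over $v$ gives
$$0\ge d_l\,\Xi-M(d_{l+1}-d_l)h(\bm e)-Q(l+1)h(\bm\tau)-\tbinom Q2(|S|+2\gamma-2).$$
Hence $\Xi\le\eps Mh(\bm e)+o(H)$ for every $\eps$.
\end{proof}

In the next two lemmas, $\bm u_1,\dots,\bm u_N$ are $r$-tuples of almost units, $\bm w\in\KK_H^q$, and the $Nr$ entries of the $\bm u_i$ are algebraically independent over $\kk_H(\bm w)$. We allow $r=0$ and $q=0$. It is essential that the constants $c$ do not depend on $N$.

\begin{lemma}\label{gcd}
Suppose that $\bm w$ is algebraically independent over $\kk_H$. For $1\le i\le N$, let $\Phi_i,\Psi_i\in\kk_H[\bm w,\bm u_i]$ be coprime, of degree at most $d$. Let $T$ be the set of places at which $\Phi_i$ and $\Psi_i$ both vanish for some $i$. There is $c=c(d,q,r)$ such that, for every ordinary integer $D\ge c\sqrt N$,
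$$|T|\le cD\,h(1,\bm w)+\frac cD\sum_{i=1}^Nh(1,\bm u_i)+o(H).$$
In particular, $|T|=o(H)$ if $q=0$.
\end{lemma}
\begin{proof}
We work in the polynomial ring $\kk_H[\bm w,\bm u_1,\dots,\bm u_N]$. Let $V_*$ be the space of polynomials of degree less than $D$ in each variable, let $M_*=\dim V_*$, and let $\mathfrak a_i=(\Phi_i,\Psi_i)$. By the Koszul resolution, the polynomials of degree at most $(q+r)D$ in $\bm w,\bm u_i$ span a space of dimension at most $c_1D^{q+r-2}$ modulo $\Phi_i,\Psi_i$, with $c_1=c_1(d,q,r)$. So $V_*\cap\mathfrak a_i$ has codimension at most $c_1M_*/D^2$ in $V_*$. If $D^2\ge2c_1N$, the space $V=V_*\cap\bigcap_i\mathfrak a_i$ has dimension $M\ge M_*/2$.

Let $J$ be a set of $M$ monomials such that $V$ projects bijectively onto their span. We claim that, for each entry $u$ of each $\bm u_i$,
\begin{equation}\label{balance}
\Big|\sum_{\mathfrak m\in J}\deg_u\mathfrak m-M\frac{D-1}2\Big|\le\frac{c_1M}D.
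\end{equation}
Indeed, $V$ has codimension at most $c_1M_*/D^2$ in $V_*\cap\bigcap_{l\neq i}\mathfrak a_l$. The latter space has the form $\bigoplus_{j<D}u^jV'$, with $V'$ free of $u$. So the number $J_j$ of monomials in $J$ of degree $j$ in $u$ is at most $\dim V'$, and $\sum_j(\dim V'-J_j)\le c_1M_*/D^2$. The expression in \eqref{balance} is $\sum_j(\frac{D-1}2-j)(\dim V'-J_j)$, and the claim follows.

Let $S$ be the set of zeros and poles of the entries $u$. For $v\in S$, order the monomials by the valuation of their factor in $\bm u_1,\dots,\bm u_N$, and choose a basis $\bm b$ of $V$ whose members have distinct lowest monomials. These monomials form a set $J$ as above. There are finitely many orders, so finitely many bases suffice. Fix also a basis $\bm e$, and write each $e_j$ as a combination of $\Phi_i,\Psi_i$ for each $i$. Let $\bm\tau$ consist of $1$ and the coefficients of all these polynomials, so that $h(\bm\tau)=o(H)$. By \eqref{balance}, for $v\in S$,
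$$\frac1M\sum_jv(b_j)\ge\frac{D-1}2\sum_uv(u)-\frac{c_1}D\sum_u|v(u)|+qD\,v(1,\bm w)+v(\bm\tau).$$
For $v\notin S$ we have $v(\bm e)\ge qD\,v(1,\bm w)+v(\bm\tau)$. If moreover $v\in T$ and $v(1,\bm w)=v(\bm\tau)=0$, then $v(\bm e)\ge1$. As $\sum_{v\in S}v(u)=0$, Lemma \ref{W} gives
$$|T|-h(1,\bm w)\le qD\,h(1,\bm w)+\frac{2c_1}D\sum_uh(u)+o(H).\qedhere$$
\end{proof}

The lemma also applies to coprime Laurent polynomials in $\bm u_i$, since monomial factors affect only $o(H)$ places.

\begin{lemma}\label{prox}
Suppose that $\bm w$ is linearly independent over $\kk_H$. Let $B\subset\Z^r$ be finite and nonempty, and let $G_i=\sum_{b\in B}g_{i,b}\bm u_i^b$, where the $g_{i,b}$ are nonzero elements of $\sum_l\kk_Hw_l$. If $|S|=o(H)$, then
$$\sum_{v\in S}\max_{1\le i\le N}\Big(v(G_i)-\min_{b\in B}v(\bm u_i^b)\Big)^+\le c(q,r)\,h(1,\bm w)+o(H).$$
\end{lemma}
\begin{proof}
We may assume that $S$ contains the zeros and poles of the entries of the $\bm u_i$, and that $B\subset[0,D)^r$. Let $V$ have the basis $\bm e$ formed by the $w_l\mathfrak m$, where $\mathfrak m$ runs over the monomials of degree less than $2D$ in each of these entries. Let $M=\dim V$.

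Take an index $i$, a vertex $b$ of the convex hull of $B$, and some $w_l$ that occurs in $g_{i,b}$. There are $M'=M/(2^rq)$ monomials $\mathfrak m$ of degree less than $D$ in each entry of $\bm u_i$. For each of them, replace $w_l\bm u_i^b\mathfrak m$ by $G_i\mathfrak m$. As $b$ is a vertex, this change is triangular, and we get a new basis. The sum of the valuations increases by $M'(v(G_i)-v(\bm u_i^b)-v(w_l))$.

Apply Lemma \ref{W} to $\bm e$ and all these bases. The minimum over $B$ is attained at a vertex. With $\bm e$ alone, the left side of \eqref{Wineq} is at least $-Mh(1,\bm w)$. Finally $\sum_v\max_l|v(w_l)|\le2q\,h(1,\bm w)$. The lemma follows with $c=2^rq+2q$.
\end{proof}

\section{Simple zeros, proof of Proposition \ref{psimple}}\label{ssimple}

Write $\Delta=\sum_{a\in A}\delta_ax^a$ and $\sigma=|A|$. We may assume that $\min A=0$, $\max A=n$, and that $A$ generates $\Lambda$. After each rescaling we take $\delta_0=1$. By \eqref{ratio},
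\begin{equation}\label{nh}
n\,h(x/y)\le\eta(x)+\eta(y).
\end{equation}
We will use splittings $\Lambda=\Lambda_1\oplus\Lambda_2$, where $\Lambda_1$ is either $\Lambda$ or the direct summand $\Lambda_0=\{a\in\Lambda:a=o(n)\}$. Choosing bases, we write $\KK[\Lambda]=\KK[\bm P^{\pm1},\bm U^{\pm1}]$. We denote by $\bm p,\bm u$ the values of $\bm P,\bm U$ at $x$.

\subsection{Large points}
Suppose that $\{x\in X:\eta(x)>CH_0\}$ is dense for every $C$. This is essentially the case treated in \cite{GSW,GNSW}. Rescale so that $\eta(1)=H_0$, and take $\Lambda_1=\Lambda_0$. For $\bm p$ outside a hypersurface, $\Delta(\bm p,\bm U)$ is squarefree and keeps all its monomials in $\bm U$. By saturation there is such an $x\in X$ with $H_0=o(H)$, where $H=\eta(x)$. Then $\delta_a\in\kk_H$ and $nh(x)=H+o(H)$. By \eqref{class} and Lemma \ref{indep}, the entries of $\bm p$ lie in $\kk_H$, and those of $\bm u$ are almost units, algebraically independent over $\kk_H$.

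Differentiation preserves the ring $\kk_H[\bm u^{\pm1}]$. An irreducible element of this ring cannot divide its derivative, because all its terms would then have the same logarithmic derivative, and hence constant ratios. So $\Delta(x)$ and its derivative are coprime in this ring. By Lemma \ref{gcd} they have $o(H)$ common zeros. Therefore $|\Sigma(x)|=o(H)$. Lemma \ref{prox}, with $N=1$ and $\bm w=(1)$, now gives $\beta(x)=o(H)$.

From now on we put $H=H_0$. Replacing $X$ by a dense subset, we may assume that $H\le\eta(x)\le C_0H$ on $X$. We rescale so that $1\in X$, and thus $\delta_a\in\KK_H$.

\subsection{Bounded height}
Suppose that $H$ is finite. Then $X\subset\kk^*$ by \eqref{nh}, and $S_0$ is finite. Every element of $\KK_H$ has degree at most $\gamma+1$ over $\kk(t)$, so $\KK_H$ is the function field of an ordinary smooth projective curve $\mathcal C$ over $\kk$. By Riemann--Roch, each place of $\KK$ has a local parameter in $\KK_H$, so it restricts to the valuation at a point of $\mathcal C$. The closure of $\Delta=0$ in $\mathcal C\times\operatorname{Spec}\kk[\Lambda]$ is a reduced divisor, all of whose components dominate $\mathcal C$. The multiplicities of its fibre over $x$ are the $\lambda_v(x)$. In characteristic zero the general fibre is reduced, and it avoids $S_0$. As $X$ is dense, $\beta(x)=0$ for some $x\in X$.

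\subsection{Regular sequences}
It remains to treat infinite $H$. Call a sequence $(x_i)$ in $\KK^*$ \emph{generic} if
$$M_{I,J}=\det(x_i^a)_{i\in I,\,a\in J}\neq0$$
for all finite sets $I$ of indices and $J\subset\Lambda$ with $|I|=|J|$. A nonzero element of $\KK[\Lambda]$ then vanishes at only finitely many $x_i$. By saturation, a finite generic sequence can be extended by an element of any dense set.

For $y\in X$ let $X(y,\eps)=\{x\in X:nh(x/y)\le\eps H\}$. Suppose first that for each $\eps>0$ one of these sets is dense. Then saturation gives an infinite generic sequence in $X$ with
\begin{equation}\label{typeA}
[x_i^n]=[x_1^n]\qquad\text{for all }i.
\end{equation}
Otherwise, fix $\eps$ such that no $X(y,\eps)$ is dense. The classes $[x^n]$ are bounded by \eqref{nh}. By compactness, the $x\in X$ for which $[x^n]$ lies within $\eps/4$ of a given finite-dimensional subspace are covered by finitely many sets $X(y,\eps)$. So we can construct an infinite generic sequence in $X$ with
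\begin{equation}\label{typeB}
\operatorname{dist}\Big([x_i^n],\ \sum_{j<i}\R[x_j^n]\Big)\ge\eps/4\qquad\text{for all }i.
\end{equation}

\textbf{Definition of regular sequences.} An infinite generic sequence in $X$ is regular if it satisfies \eqref{typeA} in the first case, and \eqref{typeB} in the second.
\smallskip

Given a regular sequence, in the first case we rescale at $x_1$ and take $\Lambda_1=\Lambda$. In the second case we take $\Lambda_1=\Lambda_0$. In both cases $|S(x_i)|=o(H)$, and $\omega_i=x_i'/x_i$ and the entries of $\bm p_i$ lie in $\kk_H$. Also $h(1,\bm u_i)\le CH$ with $C$ independent of $i$. By \eqref{class} and Lemma \ref{indep}, the entries of all the $\bm u_i$ are almost units, algebraically independent over $\kk_H$. After discarding finitely many $x_i$, they are independent over any given finitely generated extension of $\kk_H$.

We first show that few of the $\Delta(x_i)$ can vanish at the same place.

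\begin{lemma}\label{overlap}
Let $(x_i)$ be regular.
\begin{enumerate}
\item[(a)] If $|I|=2\sigma$, only $o(H)$ places have $\lambda_v(x_i)>0$ for all $i\in I$.
\item[(b)] If $|I|=\sigma$ and $|S|=o(H)$, then $\sum_{v\in S}\min_{i\in I}\lambda_v(x_i)=o(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Split $I$ into halves $I_1,I_2$. A place as in the statement, at which these $x_i$ are units, is a zero of both $M_{I_1,A}$ and $M_{I_2,A}$. These are nonzero Laurent polynomials over $\kk_H$ in disjoint sets of variables, so they are coprime. Apply Lemma \ref{gcd} to the single tuple $(\bm u_i)_{i\in I}$.

(b) For $I'\subset I$ and $J\subset A$ of equal size, let $\kappa_v(I',J)\ge0$ be $v(M_{I',J})$ minus the least valuation of a term of this determinant. Expand $M_{I',J}$ by Laplace's rule according to the classes of $J$ modulo $\Lambda_1$. Each monomial in the $\bm u_i$ that occurs in a term gets as its coefficient a product of minors, which is nonzero by genericity. So Lemma \ref{prox}, applied to a single tuple with $\bm w=(1)$, gives
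\begin{equation}\label{kappa}
\sum_{v\in S}\kappa_v(I',J)=o(H).
\end{equation}

Fix $v$ with $\lambda=\min_{i\in I}\lambda_v(x_i)>0$. Let $(z_{ia})$ be the matrix $(\delta_ax_i^a)$ with each row scaled to have valuation $0$. Its row sums have valuation at least $\lambda$. For some $\rho=\lambda(\sigma+1)^{-j}$ with $1\le j\le\sigma^2+1$, no $v(z_{ia})$ lies in $(\rho,(\sigma+1)\rho]$. Join $i$ to $a$ if $v(z_{ia})\le\rho$; every $i$ has a neighbour. Let $I'\subset I$ be a minimal nonempty set whose set $J$ of neighbours has $|J|\le|I'|$. Then $|J|=|I'|$, and Hall's theorem gives a perfect matching. So the minor of $(z_{ia})$ on $I'\times J$ has a term of valuation at most $\sigma\rho$. The sum of its columns has valuation at least $(\sigma+1)\rho$, hence so does the minor. Scaling rows and columns does not change $\kappa_v$, so $\kappa_v(I',J)\ge\rho\ge\lambda(\sigma+1)^{-\sigma^2-1}$. Now (b) follows from \eqref{kappa}.
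\end{proof}

Next we bring the multiple zeros into the form required by Lemma \ref{gcd}.

\begin{lemma}\label{codim}
Let $(x_i)$ be regular. After passing to a subsequence, there are a tuple $\bm w$ in $\KK_H$, algebraically independent over $\kk_H$, a set $S_1$ of $O(H)$ places, and coprime $\Phi_i,\Psi_i\in\kk_H[\bm w,\bm u_i]$ of bounded degree, with the following property. For each $i$, all but $o(H)$ of the places $v\notin S_1$ with $\lambda_v(x_i)\ge2$ are common zeros of $\Phi_i$ and $\Psi_i$.
\end{lemma}
\begin{proof}
Let $\Omega$ be a new variable. We distinguish two cases.

(i) Every nonzero polynomial in $\kk_H[\bm P,\Omega]$ vanishes at only finitely many $(\bm p_i,\omega_i)$. Put $\mathcal R=\KK_H[\Lambda][\Omega]$ and $\bm Y=(\bm P,\Omega)$.

(ii) Along a subsequence, all $(\bm p_i,\omega_i)$ are zeros of an irreducible $R\in\kk_H[\bm P,\Omega]$. By genericity $R$ involves $\Omega$, and we may assume that $R_\Omega=\partial R/\partial\Omega$ vanishes at none of these points. Put $\mathcal R=\KK_H[\Lambda][\Omega,1/R_\Omega]/(R)$ and $\bm Y=\bm P$. This ring is \'etale over $\KK_H[\Lambda]$.

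In both cases let $\ev_i:\mathcal R\to\KK_H$ be evaluation at $(x_i,\omega_i)$, and put
$$\Delta^\sharp=\sum_a(\delta_a'+a\delta_a\Omega)x^a,\qquad\text{so that}\quad\ev_i\Delta^\sharp=(\Delta(x_i))'.$$
Consider the minimal primes of the ideal $(\Delta,\Delta^\sharp)$ of $\mathcal R$. In case (i) none has height one, since $\Delta$ and $\theta\Delta$ are coprime by \eqref{theta}. In case (ii), by \'etaleness, differentiation extends uniquely from $\KK_H$ to a derivation $\partial$ of $\mathcal R$ with $\partial x^a=a\Omega x^a$, and $\ev_i(\partial\psi)=(\ev_i\psi)'$ for all $\psi$. Let $\mathfrak p$ be one of the minimal primes, of height one. As $\Delta$ is squarefree, it generates $\mathfrak p\mathcal R_{\mathfrak p}$. Since $\partial\Delta=\Delta^\sharp\in\mathfrak p$, we get $\partial\mathfrak p\subset\mathfrak p$. Choose a tuple $\bm\psi_{\mathfrak p}$ of generators of $\mathfrak p$ that includes $\Delta$. Then
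\begin{equation}\label{system}
\partial\bm\psi_{\mathfrak p}=\mathsf M_{\mathfrak p}\bm\psi_{\mathfrak p}
\end{equation}
for a matrix $\mathsf M_{\mathfrak p}$ over $\mathcal R$.

Let $\mathfrak a$ be the intersection of the minimal primes of height at least two ($\mathfrak a=\mathcal R$ if there is none). Its contraction to $\KK_H[\bm Y,\bm U]$ defines a set of codimension at least two, so it contains two coprime polynomials. Let $\bm w$ be a transcendence basis of the field that their coefficients generate over $\kk_H$. Codimension is preserved on contracting to $\kk_H(\bm w)[\bm Y,\bm U]$. Clearing denominators, we find coprime $\Phi,\Psi\in\kk_H[\bm w,\bm Y,\bm U]$ that lie in $\mathfrak a$. For each choice of an entry $\psi_{\mathfrak p}$ from each $\bm\psi_{\mathfrak p}$, we have
\begin{equation}\label{null}
\Big(\Phi\prod_{\mathfrak p}\psi_{\mathfrak p}\Big)^l,\ \Big(\Psi\prod_{\mathfrak p}\psi_{\mathfrak p}\Big)^l\in(\Delta,\Delta^\sharp)
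\end{equation}
for some $l$. Coprimality survives specialization of $\bm Y$ outside a hypersurface. So $\Phi_i=\ev_i\Phi$ and $\Psi_i=\ev_i\Psi$ are coprime for all but finitely many $i$.

The relations \eqref{system} and \eqref{null} involve finitely many elements of $\mathcal R$. Write them as polynomials in the $x^a$, $\Omega$ and, in case (ii), $1/R_\Omega$. Let $S_1$ consist of the zeros and poles of their coefficients and of $dt$. Fix $i$. At all but $o(H)$ places $v\notin S_1$, the element $x_i$ is a unit and $\ev_i$ takes all these elements to $v$-integers. At such a place, $\ev_i\bm\psi_{\mathfrak p}$ is a nonzero integral solution of a linear differential system with integral coefficients. It has valuation $0$, for otherwise its derivative would have smaller valuation. If $\lambda_v(x_i)\ge2$, then $\Delta(x_i)$ and its derivative vanish at $v$. By \eqref{null}, so do $\Phi_i$ and $\Psi_i$.
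\end{proof}

\subsection{Conclusion}
Below, $C$ denotes numbers independent of $N$. Take a sequence as in Lemma \ref{codim}. Lemma \ref{gcd} with $D=\lceil c\sqrt N\rceil$ gives $|\bigcup_{i\le N}\Sigma(x_i)|\le C\sqrt NH$. By Lemma \ref{overlap}(a), all but $o(H)$ places lie in fewer than $2\sigma$ of these sets. Hence
$$\sum_{i\le N}|\Sigma(x_i)|\le C\sqrt NH,$$
and so $\liminf_i\st(|\Sigma(x_i)|/H)=0$. Regularity passes to subsequences, and it is expressed by countably many internal conditions (in \eqref{typeB} it suffices to test rational combinations). By saturation there is a regular sequence with $|\Sigma(x_i)|=o(H)$ for every $i$. We now work with this sequence.

Write $\Delta(x_i)=\sum_bg_{i,b}\bm u_i^b$, where $b$ runs over the projection of $A$ to $\Lambda_2$. The $g_{i,b}$ lie in $\sum_a\kk_H\delta_a$; let $\bm w$ be a basis of this space. After discarding finitely many $x_i$, all $g_{i,b}$ are nonzero and Lemma \ref{prox} applies. For $S=\bigcup_{i\le N}\Sigma(x_i)$ it gives
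$$\sum_{v\in S}\max_{i\le N}\lambda_v(x_i)\le CH.$$
At each place,
$$\sum_{i\le N}\lambda_v(x_i)\le\sigma\max_{i\le N}\lambda_v(x_i)+N\sum_{I}\min_{i\in I}\lambda_v(x_i),$$
where $I$ runs over the subsets of $\{1,\dots,N\}$ of size $\sigma$. By Lemma \ref{overlap}(b), we conclude that $\sum_{i\le N}\beta(x_i)\le CH$ for all $N$. So the minimum of $\beta$ on $X$ is $o(H)$. \qed

\section{Covers, proof of Proposition \ref{pcover}}\label{scover}

\begin{lemma}\label{descent}
Suppose that $1$ lifts, and that the coefficients of $\Delta$ lie in a field $L$ which is algebraically closed in $\KK$. Then $E$ has a generator $y$ whose monic minimal polynomial $\Pi$ has coefficients in $L[\Lambda]$.
\end{lemma}
\begin{proof}
In characteristic zero, the complement of $\Delta=0$ in the torus has the same fundamental group over $\bar L$ and over $\bar\KK$ \cite[XIII.4.6]{SGA}. Take $1$ as base point. Over $L$ or $\KK$, the geometrically connected covers with a marked rational point above $1$ correspond to the open subgroups of this group that are stable under the absolute Galois group. The restriction $\operatorname{Gal}(\bar\KK/\KK)\to\operatorname{Gal}(\bar L/L)$ is surjective. So $Y$ descends to $L$, and we take an integral generator of its function field over $L(\Lambda)$.
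\end{proof}

Rescale at $x_0$. Part (a) is the case $L=\kk$ of the lemma. For (b), take $L=\KK_{\eta(x_0)}$, and let $S_0$ be the set of zeros and poles of the coefficients in $L$ of $\Pi$ and of its discriminant. Call $v$ \emph{good} if $v\notin S_0\cup S(x/x_0)$. The Gauss valuation of $\KK(\Lambda)$ attached to a good place is unramified in $E$, and it does not change when we rescale at $x$.

Suppose that $x$ violates (b). Rescale at $x$, put $H=\eta(x)=h(\Delta)$, and write $\lambda_v=\lambda_v(x)$. Take new $y$ and $\Pi$ from the lemma, with $L=\KK_H$. Put $\rho_v=0$ if $v$ is good and $\lambda_v=1$, and $\rho_v=\lambda_v$ otherwise. By assumption,
\begin{equation}\label{rho}
\sum_v\rho_v=o(H).
\end{equation}
Write $\KK[\Lambda]=\KK[U_1^{\pm1},\dots,U_r^{\pm1}]$ and $U_j=1+Z_j$. At the rational point of $Y$ above $1$ we have a Taylor expansion $y=\sum y_\alpha\bm Z^\alpha$ with $y_\alpha\in\KK$. We need a version of Eisenstein's theorem in which simple zeros cost nothing.

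\begin{lemma}\label{eis}
For all $v$ and $\alpha$ we have $v(y_\alpha)\ge v(\Pi)-|\alpha|\rho_v$.
\end{lemma}
\begin{proof}
The cover is described by finitely many polynomial identities in $\bm U$, so by \L o\'s's theorem we may work over an ordinary function field $K/k$. Let $\mathcal O$ be the local ring at $v$, with parameter $\tau$, and normalize $\Delta$ so that $v(\Delta)=0$. Map $\mathcal O[\bm U^{\pm1}]$ to $\mathcal S=k[[\tau,\bm T]]$ by $\bm Z=\tau^{\rho_v}\bm T$.

If $\rho_v=\lambda_v$, then $\Delta$ becomes $\tau^{\lambda_v}$ times a unit, and we put $\pi=\tau$. Otherwise $v$ is good and $\lambda_v=1$. By purity, $Y$ then extends to a finite \'etale cover of $\mathcal O[\bm U^{\pm1},1/\Delta]$, and we put $\pi=\Delta$. In both cases $\mathcal S=k[[\pi,\bm T]]$, and the cover pulls back to a finite \'etale algebra over $\mathcal S[1/\pi]$. By Abhyankar's lemma \cite[XIII.5.3]{SGA}, this is a product of rings $\mathcal S[\pi^{\pm1/e}]$. Setting $\bm T=0$ turns such a ring into a field of degree $e$ over $k((\tau))$. So our rational point lies on a factor with $e=1$. On this factor $\tau^{-v(\Pi)}y$ is integral over $\mathcal S$, hence belongs to $\mathcal S$. This is the assertion.
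\end{proof}

We now construct a differential equation of small height for $y$. Let $N$ be large; the numbers $C_j$ will not depend on $N$. Consider the $N^{r+1}$ functions
$$\bm U^b\theta^jy\qquad(b\in\{0,\dots,N-1\}^r,\ 0\le j<N).$$
After multiplication by $(\partial\Pi/\partial y)^{2N}$ they become polynomials of degree $O(N)$ in $y$ and $\bm U^{\pm1}$. Reducing modulo $\Pi$, we see that they span a $\KK$-space of dimension $M\le C_1N^r$. As $Y$ is irreducible, some $M$ Taylor coefficients determine an element of this space. So the linear relations among our functions are the solutions of $M$ linear equations. The coefficients of these equations are $\kk$-linear combinations of finitely many $y_\alpha$. By Lemma \ref{eis} and \eqref{rho}, their poles are bounded by one effective divisor of degree $h(\Pi)+o(H)\le C_2H$.

We look for a solution in polynomials in $t$ of degree at most $l\in\ZZ$. Counting in each $K_\nu$, we have $N^{r+1}(l+1)$ unknown constants and at most $M(C_2H+(\gamma+1)l+1)$ linear conditions. For large $N$ there is a nonzero solution with $l=\lfloor C_3H/N\rfloor$. Thus $y$ is annihilated by a nonzero operator $\sum_jp_j\theta^j$ with $p_j\in\KK[\Lambda]$, whose leading coefficient $p$ satisfies
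\begin{equation}\label{small}
h(p)\le C_4H/N.
\end{equation}

We claim that every irreducible factor $\Delta_1$ of $\Delta$ divides $p$. Take a valuation $\mu$ of $E$ above $\Delta_1$ with ramification index $e>1$, normalized by $\mu(\Delta_1)=1$. Over a finite unramified extension of the completion of $\KK(\Lambda)$ we can write $y=\sum_{i<e}c_i\Delta_1^{i/e}$. The operator annihilates each summand separately. As $y$ generates $E$, some summand $z$ with $i\neq0$ is nonzero. Since $\mu(z)\notin\Z$, it follows from \eqref{theta} that $\mu(\theta^jz)=\mu(z)-j$ for all $j$. If $\mu(p)=0$, the leading term of $\sum p_j\theta^jz=0$ has smaller valuation than all the others, which is impossible.

So $\Delta$ divides $p$, and $H=h(\Delta)\le h(p)$. For large $N$ this contradicts \eqref{small}. \qed

\section{Thue equations, proof of Theorem \ref{th3}}\label{sthue}

Fix an ordering of $K$. At most $4$ solutions have $xy=0$. By changing signs, it suffices to show that at most $10s+5$ solutions have $x,y>0$. Suppose instead that there are $10s+6$ such solutions $(x_i,y_i)$, for a sequence of equations with $n\to\infty$. Put $\xi_i=x_i/y_i$ and $z_i=y_i^{-n}$, and assume as we may that $m=1$. Then
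\begin{equation}\label{fz}
f(\xi_i)=z_i,\qquad\text{where}\quad f(\xi)=\sum_ja_j\xi^{n_j}.
\end{equation}
The $\xi_i$ are positive and distinct. By Descartes' rule, all square matrices $(\xi_i^a)$ with distinct $i$ and distinct $a$ are invertible. Extend the constants to $\bar k$ and pass to the ultraproduct. Then $n$ is infinite, and
\begin{equation}\label{desc}
\text{a nonzero polynomial with $j$ terms vanishes at fewer than $j$ of the $\xi_i$.}
\end{equation}

Let $\eta_i=h((a_j\xi_i^{n_j})_j)$. If $\eta_i=0$, the terms of $F(x_i,y_i)=1$ are constant, which we have excluded. Let $H=\min\eta_i\ge1$, and scale $x$ and $y$ so that the minimum is attained at the solution $(1,1)$. Then $h(a_j)\le H$. Put $\alpha_j=\st(n_j/n)$, and group the terms of $f$ into \emph{blocks} according to the value of $\alpha_j$. There are at least two blocks, as $\alpha_0=0$ and $\alpha_s=1$. We call a solution \emph{large} if $H=o(\eta_i)$, and \emph{small} otherwise.

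\subsection{Large solutions}
At scale $\eta_i$ we have $a_j\in\kk_{\eta_i}$ and $nh(\xi_i)=\eta_i+o(\eta_i)$. All terms of \eqref{fz} are almost units, including $z_i$, which is an $n$th power. By \eqref{class}, two terms of $f(\xi_i)$ agree modulo $\kk_{\eta_i}^*$ exactly when they lie in the same block. By Lemma \ref{indep}, all block sums but one vanish. So $\xi_i$ is a root of the first block or of the last. By \eqref{desc}, there are at most $s-1$ large solutions.

\subsection{Small solutions}
For these, the $\xi_i^{n_j}$ and $z_i$ are almost units at scale $H$. Let $\Gamma$ be the group that they generate. There are more than $s$ small solutions, so $a_j\in\kk_H(\Gamma)$ by Cramer's rule. Choose a linear form $\ell$ on the real span of $[\Gamma]$ that is injective on $[\Gamma]$. Put $X_i=\ell([\xi_i^n])$, so that $\mu_\ell(\xi_i^{n_j})=\alpha_jX_i$. For real $X$ let
$$\varphi(X)=\min_j\big(\mu_\ell(a_j)+\alpha_jX\big),\qquad f_X(\xi)=\sum\hat a_j\xi^{n_j},$$
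where the sum is over the $j$ that attain the minimum. The terms of $f_{X_i}(\xi_i)$ agree modulo $\kk_H^*$. So either $f_{X_i}(\xi_i)=0$, or it is the leading term of $f(\xi_i)$, in which case
\begin{equation}\label{lead}
f_{X_i}(\xi_i)=z_i,\qquad\ell([z_i])=\varphi(X_i).
\end{equation}
A given $j$ attains the minimum on an interval, and $f_X$ does not change in the interior of that interval. So $j$ occurs in at most three different polynomials $f_X$. By \eqref{desc}, at most $3(s+1)$ solutions fail \eqref{lead}. The same argument for $-\ell$ shows that, with at most $3(s+1)$ further exceptions,
$$\ell([z_i])=\psi(X_i),\qquad\text{where}\quad\psi(X)=\max_j\big(-\mu_{-\ell}(a_j)+\alpha_jX\big).$$
We discard all these exceptions.

At most $s$ of the remaining solutions have the same $X_i$. Indeed, if $s+1$ of them do, and $i_0$ is one of them, then their ratios $(\xi_i/\xi_{i_0})^{n_j}$ and $z_i/z_{i_0}$ lie in $\kk_H$. Solving \eqref{fz} gives $a_j\xi_{i_0}^{n_j}/z_{i_0}\in\kk_H$ for all $j$. Then $\eta_{i_0}=o(H)$, which is false. So at most $2s$ solutions have the least or the greatest value of $X_i$.

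If any solution is left, the convex function $\psi-\varphi$ has three zeros, so it vanishes between these two extreme values. As $\varphi$ is concave and $\psi$ is convex, $\varphi$ is linear there. In the interior of this interval, $f_X$ is therefore a fixed polynomial $g$ supported on one block. By \eqref{lead}, the $\xi_i$ that are left are roots of $f-g\neq0$. By \eqref{desc} there are at most $s$ of them.

Altogether we have at most $(s-1)+6(s+1)+2s+s=10s+5$ solutions, a contradiction. \qed

\end{document}
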